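\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{challenge}{Challenge}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\LOCAL}{\mathsf{LOCAL}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\fast}{\mathrm{fast}}
\newcommand{\slow}{\mathrm{slow}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}

\title{Tight Bounds for Local Computation of Set Cover\\ via Two-Speed Updates}
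\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the query complexity of Local Computation Algorithms (LCAs) for set cover, up to a constant factor in the exponent. Let $\Delta$ bound the set sizes and $f$ the element frequencies. Mitrovi\'c, Ramachandran, Rubinfeld, and Singhal (2026) obtained an $O(\log\Delta)$-approximation with $\Delta^{O(\log f)}$ probes. They asked whether the exponent can be reduced, and whether $\poly(\Delta,f)$ probes suffice.

We show that the complexity is $\Delta^{\Theta(1+\log f/\log\log\Delta)}$ for every $f\ge2$. Thus the exponent can be reduced, but polynomially many probes suffice only when $f$ is polylogarithmic in $\Delta$. Our LCA has expected approximation ratio $(1+o(1))\ln\Delta$ and allows arbitrary set costs. Our lower bound holds for adaptive algorithms, for unit costs, and even for estimating the optimum. The two bounds extend to the trade-off $\Delta^{\Theta(1+\log f/\log\alpha)}$ for ratios $\alpha$ up to a fixed power of $\Delta$.
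\end{abstract}

\section{Introduction}

A Local Computation Algorithm (LCA) \cite{RTVX11,ARVX12} gives access to a solution of a large instance without constructing it. Asked about one piece of the solution, it probes a few places in the input and answers. The answers to all possible queries must fit together.

We study how many probes this takes for set cover, when each set has at most $\Delta$ elements and each element lies in at most $f$ sets. The benchmark is the greedy algorithm, whose approximation ratio is at most $1+\ln\Delta$ \cite{Chv79}.

\paragraph{From distributed rounds to probes.}
Kuhn, Moscibroda, and Wattenhofer \cite{KMW06} compute an $O(\log\Delta)$-approximate cover in $O(\log\Delta\log f)$ rounds of the $\LOCAL$ model. Exploring the whole neighborhood of that radius, as Parnas and Ron \cite{PR07} proposed, takes $(\Delta f)^{O(\log\Delta\log f)}$ probes. Grunau, Mitrovi\'c, Rubinfeld, and Vakilian \cite{GMRV20} reduced this to $\Delta^{O(\log\Delta+\log f\log\log(\Delta f))}$. The best previous bound is $2^{O(\log\Delta\log f)}=\Delta^{O(\log f)}$, due to Mitrovi\'c, Ramachandran, Rubinfeld, and Singhal \cite{MRRS26}. They asked for any asymptotic improvement of the exponent, and whether $\poly(\Delta,f)$ is attainable. Both are parts of one question.
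\begin{center}
\emph{How many probes does an LCA for $O(\log\Delta)$-approximate set cover need?}
\end{center}
We prove that the answer is $\Delta^{\Theta(1+\log f/\log\log\Delta)}$. For $f=\poly\log\Delta$, this lowers the bound from $\Delta^{O(\log\log\Delta)}$ to $\poly(\Delta)$. For $f=\Delta$, it shows that $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ probes are necessary.

\paragraph{Open problems.}
The constant in the exponent remains undetermined. We count only probes, and have not tried to bound space or seed length. It would also be interesting to know whether the round bound of Corollary~\ref{cor:main} is optimal for $f=\Delta$.

\subsection{Overview of our results and approach}

\begin{theorem}\label{thm:upper}
Let $\Delta\ge4$, $f\ge2$ and $\ln\Delta\le\alpha\le\Delta$. There is an LCA for set cover with arbitrary positive costs that makes $\Delta^{O(1+\log f/\log\alpha)}$ probes per query in the worst case, and whose cover has expected cost at most $(\ln\Delta+O(\alpha^{7/8}))\cdot\opt$.

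In particular, $\Delta^{O(1+\log f/\log\log\Delta)}$ probes suffice for the ratio $(1+o(1))\ln\Delta$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\Delta$ exceed a sufficiently large absolute constant, let $f\ge2$, and let $\ln\Delta\le\alpha\le\Delta^{1/100}$. Every LCA for set cover with expected approximation ratio $\alpha$ needs $\Delta^{\Omega(1+\log f/\log\alpha)}$ probes. So does every algorithm that estimates $\opt$ within a factor $\alpha$. Both statements hold for unit-cost instances of size $\Delta^{O(1+\log f/\log\alpha)}$.
\end{theorem}

All hidden constants are absolute. For fixed $\eps>0$ and large $\Delta$, the two theorems match for all $f\ge2$ and all ratios $(1+\eps)\ln\Delta\le\alpha\le\Delta^{1/100}$. The hard instances have size polynomial in the lower bound, so allowing a factor polylogarithmic in the input size does not change the conclusion.

\begin{corollary}\label{cor:main}
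\begin{enumerate}
\item[(i)] For unit costs, $\opt$ can be estimated within a factor $O(\log\Delta)$ using $\Delta^{O(1+\log f/\log\log\Delta)}$ probes.
\item[(ii)] A cover of expected cost at most $(1+o(1))\ln\Delta\cdot\opt$ can be computed in
$O\bigl(\frac{\log\Delta}{\log\log\Delta}\bigl(1+\frac{\log f}{\log\log\Delta}\bigr)\bigr)$
rounds of the $\LOCAL$ model.
\end{enumerate}
\end{corollary}

\subsubsection{Organization of the paper}
Section~\ref{sec:local} presents a distributed algorithm and bounds its approximation ratio. Section~\ref{sec:lca} simulates it exactly by an LCA, which proves Theorem~\ref{thm:upper}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and does not depend on those two sections. Section~\ref{sec:cor} proves the corollary. The informal discussion below assumes unit costs.

\subsubsection{Starting point: greedy with rising prices}
Give each uncovered element a price that rises exponentially from $1/\Delta$ to $1$. The \emph{load} of a set is the total price of its uncovered elements. Greedy buys a set when its load reaches $1$. The usual distributed version doubles the prices in each of $\log\Delta$ phases, and in \cite{MRRS26} each phase multiplies the number of probes by $\poly(f)$. Raising prices by a factor $B$ per phase leaves only $\log_B\Delta$ phases. However, loads can then reach $B$, and the ratio suffers accordingly.

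\begin{challenge}\label{ch:ratio}
Use $\log_B\Delta$ phases, with $B$ a power of $\log\Delta$, and keep the ratio of greedy.
\end{challenge}

\subsubsection{Two-speed updates (Sections~\ref{sec:local} and~\ref{sec:lca})}
The analysis of greedy only needs the load of each set to be about $1$ \emph{on average over time}. We therefore buy each set at a random time, at a rate governed by two weights. The \emph{fast} weight changes by a factor $B$ per round. It reacts within one phase and usually keeps the load below $\poly(B)$. The \emph{slow} weight performs multiplicative updates with a small step throughout the execution. Since the loads it sees are bounded, it brings their average down to $1+o(1)$. The loss of $\poly(B)$ thus becomes additive in the ratio, which resolves Challenge~\ref{ch:ratio}.

The algorithm has $O(\log_B\Delta\cdot(1+\log_B f))$ rounds, and we simulate it with a branching factor of $\poly(B)$ per round.

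\subsubsection{A nested planted cover (Section~\ref{sec:lower})}
Our hard instances have $\Theta(\log\Delta/\log\alpha)$ levels of elements. Each element has one planted set among its $f$ sets. To tell an element of level $i$ from an element of a higher level, one has to notice its planted set. That set looks like a decoy until one can recognize the elements of level $i-1$. So each level should cost a factor $f$. We prove this by bounding the distinguishing advantage that an algorithm gains \emph{per probe}, a quantity that satisfies a short recurrence.

\subsection{Comparison to the Most Relevant Prior Work}
Our simulation uses the pruning recurrence of Ghaffari \cite{Gha22}, which \cite{MRRS26} applied to set cover. The idea of charging early termination to the output also appears in \cite{KMNT20,MRRS26}. Our saving comes from simulating a different distributed algorithm, which needs no retroactive updates.

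The fast weight resembles the desire levels of \cite{Gha16}. Polylogarithmic step sizes were used to save a $\log\log$ factor in rounds for vertex cover \cite{BCS17} and for $f(1+\eps)$-approximate set cover \cite{EGM18}. The slow weight follows the sampled multiplicative updates of \cite{GK95,KY14}. The new ingredient is the use of one weight to bound the loads seen by the other.

Layered hard instances go back to \cite{KMW16} and were used for matching in \cite{KMNT20,BRR23}. Measuring statistical distance per query is close to the Hellinger distinguishing cost of Ben-David and Blais \cite{BB20}. Stopping a decision tree at a large likelihood ratio appears in \cite{BDG20}. We prove all the properties that we use.

\subsection{Related Work}
\paragraph{Estimating the optimum.}
Nguyen and Onak \cite{NO08} and Yoshida, Yamamoto, and Ito \cite{YYI09} estimate $\opt$ by simulating greedy locally. Alon \cite{Alon10} showed that $(1+o(1))\ln\Delta$ is the best ratio achievable with a number of probes independent of the input size, already for dominating set. The leading constant of the ratio in Theorem~\ref{thm:upper} is therefore optimal.

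\paragraph{Other lower bounds.}
Behnezhad, Roghani, and Rubinstein \cite{BRR23} proved that $(1-\eps)$-approximate matching needs $\Delta^{\Omega(1/\eps)}$ probes. Cohen and Roghani \cite{CR26} matched this on bipartite graphs. Fleming, Hopkins, and Yoshida \cite{FHY26} prove sensitivity and locality lower bounds for covering problems.

\section{Preliminaries}

\subsection{Set Cover and Local Computation Algorithms}
An instance consists of $n$ elements and a list of $m$ nonempty sets that together cover them. Each set $S$ has a cost $c_S>0$, and $\opt$ is the least cost of a cover. For an element $e$, let $S_e$ be the first cheapest set in the list of sets containing $e$, and let $c_e$ be its cost.

Sets and elements have identifiers in $[m]$ and $[n]$. Algorithms know $m$, $n$, and the upper bounds $\Delta$ and $f$. A \emph{probe} names any vertex of the set--element incidence graph and asks for its degree, its $i$th neighbor, or (for a set) its cost.

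\begin{definition}
An \emph{LCA for set cover} answers the queries ``is $S$ in the cover?'' and ``which set of the cover contains $e$?'' It keeps no state between queries, but all queries share an unbounded random string. For each value of that string, the answers must describe one cover. An algorithm \emph{estimates $\opt$ within a factor $\alpha$} if its output lies in $[\opt,\alpha\cdot\opt]$ with probability at least $2/3$.
\end{definition}

Write $y(S)=\sum_{e\in S}y_e$. Summing over the sets of an optimal cover gives the following.

\begin{fact}\label{fact:dual}
If nonnegative random variables $y_e$ satisfy $\E[y(S)]\le\beta c_S$ for every $S$, then $\E\sum_e y_e\le\beta\cdot\opt$. In particular, $\sum_e c_e\le\Delta\cdot\opt$.
\end{fact}

\subsection{Tail Bounds}
\begin{fact}\label{fact:tail}
Let $X$ be a Poisson variable or a sum of independent indicators, with $\E X\le\mu$. Let $T$ and $g$ be positive integers.
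\begin{enumerate}
\item[(A)] If $T\ge6\mu$, then $\Pr[X\ge T]\le\mu^T/T!\le2^{-T}$.
\item[(B)] If $T\ge2g$, then $\Pr[X\ge T]\le(2\mu/T)^g$.
\end{enumerate}
\end{fact}
Both follow from Markov's inequality and $\E[X(X-1)\cdots(X-g+1)]\le\mu^g$, with $g=T$ in (A).

\section{A Distributed Algorithm with Two-Speed Updates}\label{sec:local}

\subsection{Description of the algorithm}
Put $B=\max\{4,\lceil\alpha^{1/8}\rceil\}$, so that $B\le\Delta$ and $\ln\Delta\le B^8$. Define
\[
r=8(\lceil\log_B f\rceil+10),\quad N=r\lceil\log_B\Delta\rceil,\quad h=\frac{\ln\Delta}{N},\quad \zeta=B^{-r/4},\quad \Lambda=B^{16}.
\]
There are $N$ rounds, and $r$ consecutive rounds play the role of a phase. We have
\begin{equation}\label{eq:param}
\exp(hr)\le B,\qquad N/r\le B^8,\qquad 4f\zeta N\le1/B.
\end{equation}
The last inequality uses $f\le B^{r/8-10}$ and $r\le B^{r/8}$.

Round $t$ occupies the time interval $(t-1,t]$. The \emph{price} of $e$ at time $\tau\in[0,N]$ is
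\[
p_e(\tau)=c_e\exp(h\tau)/\Delta,
\]
which rises from $c_e/\Delta$ to $c_e$. The two speeds $\nu\in\{\fast,\slow\}$ have parameters
\[
a_\fast=B,\quad\sigma_\fast=\frac1{B+1},\qquad
a_\slow=1+\frac1B,\quad\sigma_\slow=B^{-5},\qquad
b_\nu=\frac{1-\sigma_\nu a_\nu}{1-\sigma_\nu}.
\]
Thus $0<b_\nu<1$, $b_\fast=1/B$, and $\sigma_\nu(a_\nu-b_\nu)=1-b_\nu$.

For each set $S$ and round $t$, the random string supplies the following, all independently:
\begin{itemize}
\item an exponential variable $\xi_{S,t}>0$ of mean $1$;
\item for each $\nu$, a Poisson process $\Pi_{S,t,\nu}$ of points $(e,\tau)\in S\times(t-1,t]$, with intensity $\sigma_\nu p_e(\tau)/c_S$.
\end{itemize}
The procedure is Algorithm~\ref{alg:main}. In it, $A_t$ denotes the elements still alive after round $t$. The rules for retiring and aborting are there only to bound the number of probes in Section~\ref{sec:lca}.

\begin{algorithm}[ht]
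\caption{Set cover with two-speed updates}\label{alg:main}
Let $A_0$ contain all elements, and let $w^1_{S,\nu}=\zeta$ for all $S,\nu$. For $t=1,\dots,N$:
\begin{enumerate}
\item \textbf{Buy.} Put $w^t_S=w^t_{S,\fast}+w^t_{S,\slow}$ and $x^t_S=w^t_S-2\zeta$. If $\xi_{S,t}\le x^t_S$, buy $S$ at time $t-1+\xi_{S,t}/x^t_S$.
\item \textbf{Remove elements.} For $e\in A_{t-1}$ and $1\le j\le t$, let
\[
C_{j,t}(e)=\{S\ni e:\ \xi_{S,t}\le B^{t-j}w^j_S\}.
\]
If $|C_{j,t}(e)|>\Lambda^{t-j}$ for some $j<t$, then $e$ \emph{retires}, and $\tau_e=t-1$. Otherwise, if a set containing $e$ is bought in this round, let $\tau_e$ be the earliest time of such a purchase. If neither happens, put $e$ in $A_t$.
\item \textbf{Test.} For each $S$ and $\nu$, the test \emph{aborts} if, for some $0\le j<t$, more than $\Lambda^{t-j}$ points of $\Pi_{S,t,\nu}$ have their element in $A_j$. It \emph{passes} if it does not abort and some point $(e,\tau)$ has $e\in A_t$ or $\tau<\tau_e$.
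\item \textbf{Update.} If the test passes, let $w^{t+1}_{S,\nu}=a_\nu w^t_{S,\nu}$. Otherwise let $w^{t+1}_{S,\nu}=\max\{\zeta,b_\nu w^t_{S,\nu}\}$.
\end{enumerate}
\textbf{Completion.} Put $\tau_e=N$ for $e\in A_N$. Buy $S_e$ for every $e$ that retired or lies in $A_N$.
\end{algorithm}

A set continues to take part after it is bought. The output consists of all sets bought at least once, and it is always a cover.

\subsection{Approximation Ratio}

\begin{theorem}\label{thm:ratio}
The expected cost of Algorithm~\ref{alg:main} is at most $(\ln\Delta+O(B^7))\cdot\opt$.
\end{theorem}

Define the final price of an element, and the \emph{load} of a set in round $t$, by
\[
y_e=p_e(\tau_e),\qquad
\ell_t(S)=\frac1{c_S}\sum_{e\in S}\int_{t-1}^t p_e(\tau)\,\one[\tau<\tau_e]\,d\tau .
\]
We have $\int_0^{\tau_e}p_e=(y_e-c_e/\Delta)/h$, and $c_e\le c_S$ for $e\in S$. Hence
\begin{equation}\label{eq:loads}
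\frac{y(S)}{c_S}\le1+h\sum_t\ell_t(S),\qquad
\sum_{S,t}c_S\ell_t(S)\le\frac fh\sum_e y_e .
\end{equation}
The history before the tests of round $t$ determines $\ell_t(S)$. Given that history, the number of points of $\Pi_{S,t,\nu}$ with $e\in A_t$ or $\tau<\tau_e$ is Poisson with mean $\sigma_\nu\ell_t(S)$. We write $x^t(e)=\sum_{S\ni e}x^t_S$.

We first show that the final prices pay for the cover. We then bound $\E[y(S)]$ for each set.

\subsubsection{The prices pay for the cover}

\begin{lemma}\label{lem:retire}
Each element retires with probability at most $1/\Delta$.
\end{lemma}
\begin{proof}
Let $g=\lceil\log_2\Delta\rceil+2\le2B^8$, so that $\Lambda\ge4gB$. Suppose $e$ retires in round $j+u$, where $u\ge1$, because $|C_{j,j+u}(e)|>\Lambda^u$. Then $e\in A_{j-1}$, and no set containing $e$ is bought in round $j$.

Condition on the rounds before $j$. Put $x=x^j(e)$ and $v=\sum_{S\ni e}w^j_S\le x+2f\zeta$. The probability that no set containing $e$ is bought in round $j$ is $\exp(-x)$. Independently of this event, $|C_{j,j+u}(e)|$ is a sum of independent indicators with mean at most $B^uv$. By Fact~\ref{fact:tail}(B) and $v^g\le g^g(\exp(v)-1)$, it exceeds $\Lambda^u$ with probability at most
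\[
\bigl(2v(4g)^{-u}\bigr)^g\le2^{-ug}(\exp(v)-1).
\]
So both events occur with probability at most $2^{-ug}\bigl(1-\exp(-x)+4f\zeta\bigr)$.

There is at most one round $j$ in which $e\in A_{j-1}$ and a set containing $e$ is bought. Therefore
\[
\sum_j\E\bigl[\one[e\in A_{j-1}]\,(1-\exp(-x^j(e)))\bigr]\le1 .
\]
Summing over $j$ and $u$, the probability of retiring is at most $2^{1-g}(1+4f\zeta N)\le1/\Delta$.
\end{proof}

\begin{lemma}\label{lem:cost}
The expected cost of the cover is at most $(1+1/B)\,\E\sum_e y_e+2\cdot\opt$.
\end{lemma}
\begin{proof}
Fix $S$ and $\nu$, and omit them from the notation. The update rule gives
\[
w^{t+1}-\zeta\le b(w^t-\zeta)+(a-b)w^t\cdot\one[\text{the test passes}].
\]
Given the history, the test passes with probability at most $\sigma\ell_t$. Since $\sigma(a-b)=1-b$,
\[
\E[w^{t+1}-\zeta]\le b\,\E[w^t-\zeta]+(1-b)\,\E[w^t\ell_t].
\]
Summing over $t$ and using $w^{N+1}\ge w^1=\zeta$ gives $\sum_t\E[w^t-\zeta]\le\sum_t\E[w^t\ell_t]$. Now add the two speeds and sum over sets. By \eqref{eq:loads}, the expected cost of the purchases in Step~1 is at most
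\begin{equation}\label{eq:buy}
\E\sum_{S,t}c_Sx^t_S\le\E\sum_{S,t}c_S(x^t_S+2\zeta)\ell_t(S)
\le\E\sum_{S,t}c_Sx^t_S\ell_t(S)+\frac1B\,\E\sum_e y_e .
\end{equation}
Here we used $2f\zeta/h\le2f\zeta N\le1/B$.

The contribution of an element $e$ and a round $t$ to the first sum on the right is
\[
x^t(e)\int_{t-1}^t p_e(\tau)\,\one[\tau<\tau_e]\,d\tau,
\]
which vanishes unless $e\in A_{t-1}$. Condition on the earlier rounds and suppose $e\in A_{t-1}$. Let $\theta$ be the first time in round $t$ at which a set containing $e$ is bought, or $\infty$ if there is none. Then $\tau_e\le\theta$. On $(t-1,t]$, the variable $\theta$ has density $x^t(e)\Pr[\theta>\tau]$. So the expected contribution is at most $\E[p_e(\theta);\,\theta\le t]$.

At most one round has both $e\in A_{t-1}$ and $\theta\le t$. Charge $e$ the amount $p_e(\theta)$ for that round, if it exists, and charge it $c_e$ if it causes a purchase in the completion step. An element that does not retire is charged exactly $y_e$. An element that retires is charged at most $2c_e$. By Lemma~\ref{lem:retire} and Fact~\ref{fact:dual}, the expected total charge is at most $\E\sum_e y_e+2\cdot\opt$. Adding the last term of \eqref{eq:buy} proves the lemma.
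\end{proof}

\subsubsection{The fast weight bounds the load}
Fix a set $S$ for the rest of this section, and write $\ell_t=\ell_t(S)$. Let
\[
L_t=\frac1{c_S}\sum_{e\in S\cap A_t}p_e(t).
\]
Prices grow by a factor of at most $B$ in $r$ rounds, and the sets $A_t$ decrease. Therefore
\begin{equation}\label{eq:L}
L_0\le1,\qquad \ell_{t+1}\le BL_t,\qquad
L_t\le BL_{j-1}\ \text{ and }\ L_t\le B\ell_j\quad\text{for } \max\{0,t-r\}<j\le t.
\end{equation}
Let $G_t$ be the event that $L_0,\dots,L_t\le B^{13}$, and put $\delta=2^{1-\Lambda}$.

Condition on a history before the tests of round $t$ in which $G_{t-1}$ holds. For $j<t$, the number of points of $\Pi_{S,t,\nu}$ with element in $A_j$ is Poisson with mean at most $B^{t-j}L_j\le\Lambda^{t-j}/6$. By Fact~\ref{fact:tail}(A), the test aborts with probability at most $\sum_{u\ge1}2^{-\Lambda^u}\le\delta$. So, for such a history,
\begin{equation}\label{eq:pass}
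\Pr[\text{the test of speed $\nu$ passes}]\ge1-\exp(-\sigma_\nu\ell_t)-\delta .
\end{equation}

\begin{lemma}\label{lem:fast}
We have $\Pr[G_N]\ge1-1/\Delta$. Moreover, $\E\bigl[\one[G_{t-1}]\,(\ell_t-B^4)^+\bigr]=O(1/B)$ for every $t$.
\end{lemma}
\begin{proof}
We first show that, for every $t$ and every $z>B$,
\begin{equation}\label{eq:tail}
\Pr[G_t\text{ and }L_t\ge z]\le4\exp\bigl(-z/(2B^2)\bigr)+5\delta .
\end{equation}
By \eqref{eq:L}, the event is empty unless $t>r$. Call a round $j\in\{t-r+1,\dots,t-1\}$ \emph{unlucky} if $G_{j-1}$ holds, $\ell_j\ge z/B$, and the fast test does not pass. By \eqref{eq:pass} and Markov's inequality, more than $r/4$ rounds are unlucky with probability at most $4\exp(-z/(2B^2))+4\delta$.

Suppose that the event in \eqref{eq:tail} holds and at most $r/4$ rounds are unlucky. By \eqref{eq:L}, the fast test passes in all the other rounds of this range. Hence
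\[
w^t_{S,\fast}\ge\zeta B^{(r-1)-r/2}=B^{r/4-1}\ge B^{21},
\]
and so $x^t_S\ge\Lambda$. Yet $S$ is not bought in round $t$, because $L_t>0$. This requires $\xi_{S,t}>\Lambda$, which has probability at most $\delta$. This proves \eqref{eq:tail}.

If $G_N$ fails, then by \eqref{eq:L} some multiple $t$ of $r$ has $L_t>B^{12}$. For the first such multiple, $G_t$ holds, again by \eqref{eq:L}. Thus $G_N$ fails with probability at most
\[
B^8\bigl(4\exp(-B^{10}/2)+5\delta\bigr)\le\exp(-B^8)\le1/\Delta .
\]
Finally, $\ell_t\le BL_{t-1}$, so the expectation in the lemma is at most
\[
B\int_{B^3}^{B^{13}}\Pr[G_{t-1}\text{ and }L_{t-1}\ge z]\,dz
\le8B^3\exp(-B/2)+5\delta B^{14}=O(1/B).\qedhere
\]
\end{proof}

\subsubsection{The slow weight bounds the average load}

\begin{lemma}\label{lem:slow}
$\E[y(S)]\le(\ln\Delta+O(B^7))\,c_S$.
\end{lemma}
\begin{proof}
Write $a,b,\sigma,w^t$ for the slow parameters and the slow weight of $S$.

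We first bound the final weight. Let $T\le N$ be the largest index such that $S$ is not bought in rounds $1,\dots,T$. We have $T\ge1$, because $x^1_S=0$. Since $x\exp(-x)\le1-\exp(-x)$,
\[
\E[x^T_S]\le\sum_t\E\bigl[x^t_S\,\one[T\ge t]\bigr]
\le\sum_t\Pr[S\text{ is first bought in round }t]\le1 .
\]
No test of $S$ passes after round $T+1$. Hence $w^{N+1}\le a^2(x^T_S+\zeta)$, and $\E[w^{N+1}]\le4$.

Let $X$ be the number of slow tests of $S$ that pass. Then $w^{N+1}\ge\zeta a^Xb^N$, so Jensen's inequality gives
\[
\E[X]\ln a\le N\ln(1/b)+\ln(4/\zeta).
\]
We have $\ln a\ge\frac1{B+1}$, \ $\ln(1/b)\le\frac{\sigma(a-1)}{1-\sigma a}\le\frac{\sigma}{B-1}$, and $\ln(4/\zeta)\le r\ln B$. Therefore
\[
\E[X]/\sigma\le(1+O(1/B))N+O(B^6r\ln B).
\]
On the other hand, $\sigma B^4=1/B$, so $1-\exp(-\sigma\ell)\ge(1-1/B)\,\sigma\min\{\ell,B^4\}$ for all $\ell\ge0$. By \eqref{eq:pass},
\[
\E[X]/\sigma\ge(1-1/B)\sum_t\E\bigl[\one[G_{t-1}]\min\{\ell_t,B^4\}\bigr]-N\delta/\sigma .
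\]
Here $\delta/\sigma=O(1/B)$. Combining the last two displays with Lemma~\ref{lem:fast} gives
\[
\sum_t\E\bigl[\one[G_{t-1}]\,\ell_t\bigr]\le(1+O(1/B))N+O(B^6r\ln B).
\]
Now use \eqref{eq:loads} when $G_N$ holds, and $y(S)\le\Delta c_S$ when it fails. Since $hN=\ln\Delta$ and $hr\le\ln B$,
\[
\E[y(S)]/c_S\le2+(1+O(1/B))\ln\Delta+O(B^6\ln^2B).
\]
This is $\ln\Delta+O(B^7)$, because $\ln\Delta\le B^8$.
\end{proof}

Theorem~\ref{thm:ratio} follows from Lemma~\ref{lem:cost}, Lemma~\ref{lem:slow} and Fact~\ref{fact:dual}, again using $\ln\Delta\le B^8$.

\section{Designing the LCA}\label{sec:lca}

\subsection{Description of the oracles}
Two oracles simulate Algorithm~\ref{alg:main} exactly.
\begin{itemize}
\item $\textsc{Element}(e,t)$ reports whether $e\in A_t$. If not, it reports $\tau_e$ and either that $e$ retired or a set whose purchase removed it.
\item $\textsc{Set}(S,t)$ reports the weights $w^j_{S,\nu}$ for all $j\le t+1$.
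\end{itemize}
For $t=0$ the answers are known, and no call is made.

\paragraph{Oracle $\textsc{Element}(e,t)$.}
Weights grow by a factor of at most $B$ per round, so
\[
C_{1,t}(e)\supseteq C_{2,t}(e)\supseteq\dots\supseteq C_{t,t}(e).
\]
The last family includes every set containing $e$ that is bought in round $t$.

The oracle first calls $\textsc{Element}(e,t-1)$, and returns that answer if $e\notin A_{t-1}$. It then finds $C_{1,t}(e)$ from the random string, using $w^1_S=2\zeta$. For $j=1,\dots,t-1$ it does the following. If $|C_{j,t}(e)|>\Lambda^{t-j}$, it reports that $e$ retires. Otherwise it calls $\textsc{Set}(S,j)$ for every $S\in C_{j,t}(e)$, which determines $C_{j+1,t}(e)$. After the loop it knows $x^t_S$ for all $S\in C_{t,t}(e)$, and it completes Step~2.

\paragraph{Oracle $\textsc{Set}(S,t)$.}
The oracle calls $\textsc{Set}(S,t-1)$, computes $c_e$ for all $e\in S$, and generates the two Poisson processes. For each process it goes through $j=0,\dots,t-1$, keeping the points whose element is in $A_j$. If there are more than $\Lambda^{t-j}$ of them, the test aborts. Otherwise it calls $\textsc{Element}(e,j+1)$ for each of them. The calls for $j=t-1$ decide whether the test passes, and the oracle applies Step~4.

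\subsection{Query Complexity}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
A query about a set $S$ is answered from $\textsc{Set}(S,N)$ and from $\textsc{Element}(e,N)$ for $e\in S$. A query about an element $e$ is answered from $\textsc{Element}(e,N)$. By Theorem~\ref{thm:ratio}, the ratio is $\ln\Delta+O(\alpha^{7/8})$.

Give $\textsc{Element}(\cdot,t)$ the index $2t-1$, and give $\textsc{Set}(\cdot,t)$ the index $2t$. A call of index $i$ makes at most $2\Lambda^{i-i'}$ calls of each index $i'<i$, and no others. The worst-case size $R(i)$ of its recursion tree therefore satisfies
\[
R(i)\le1+2\sum_{i'=1}^{i-1}\Lambda^{i-i'}R(i').
\]
By induction, $R(i)\le1+\frac23(4\Lambda)^i\le(4\Lambda)^i$. Each call makes $O(\Delta f)$ probes of its own. Since $4\Lambda\le B^{17}$, $N\le2r\log_B\Delta$ and $f\le\Delta^r$, the number of probes per query is at most
\[
O(\Delta^2f)\,(4\Lambda)^{2N}\le O(\Delta^2f)\,\Delta^{68r}=\Delta^{O(r)}=\Delta^{O(1+\log f/\log\alpha)}.\qedhere
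\]
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

In this section all costs are $1$. Put
\[
W=\lceil100\alpha^2\rceil,\qquad k=\lfloor\tfrac12\log_W\Delta\rfloor,\qquad M=(Wf)^{6k}.
\]
For large $\Delta$, the hypotheses of Theorem~\ref{thm:lower} give $20\le k\le\alpha$ and $W\ge288^2$. They also give
\begin{equation}\label{eq:scale}
(Wf)^k=\Delta^{\Theta(1+\log f/\log\alpha)}.
\end{equation}

\subsection{The hard instances}
A \emph{blueprint} gives each set and each element a collection of \emph{slots} (half-edges). Each slot has a \emph{level} in $[k]$ and is either \emph{planted} or \emph{ordinary}. These two attributes form its \emph{kind}. Each kind must occur equally often among sets and among elements.

To draw an instance from a blueprint, take a uniformly random perfect matching between the set slots and the element slots of each kind. Order the slots of every vertex uniformly at random, and assign the identifiers uniformly at random. Finally, delete repeated entries from the adjacency lists. An algorithm sees only these lists, and not the kinds.

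\paragraph{The \textsc{yes} blueprint.}
Let $D_j=W^{2(k-j)}$ for $j\in[k]$, and let $D_{k+1}=0$. An element of \emph{level} $j$ has one planted slot and $f-1$ ordinary slots, all of level $j$. A set has a \emph{type} $a\in[k+1]$, and its slots are:
\begin{itemize}
\item $o_{a,j}=D_j-D_{j+1}$ ordinary slots of level $j$, for each $j\le a-2$;
\item $o_{a,a-1}=D_{a-1}-WD_a$ ordinary slots of level $a-1$, if $a\ge2$;
\item $WD_a$ planted slots of level $a$, if $a\le k$.
\end{itemize}
We call the sets of type $k+1$ \emph{decoys}. Sets of type $1$ have $WD_1\le\Delta$ slots, and all other sets have $D_1$. The following property is immediate from the list above.
\begin{itemize}
\item[$(\ast)$] Let $i\le k-1$. A set of type $a\ge i+1$ has $D_j-D_{j+1}$ slots of each level $j<i$, all ordinary. It has $D_i$ further slots, and all but at most $D_i/W$ of them are ordinary of level $i$.
\end{itemize}
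The number $m_a$ of sets of type $a$ and the number $n_j$ of elements of level $j$ are given by
\[
m_{k+1}=M\bigl((f-1)W^3\bigr)^k,\qquad
m_j=\frac1{(f-1)W}\sum_{a>j}m_a\frac{o_{a,j}}{D_j},\qquad n_j=WD_jm_j .
\]
These equations balance every kind. Each ratio $o_{a,j}/D_j$ is $1-W^{-2}$, $1-W^{-1}$ or $1$. By downward induction, $m_j$ is a positive multiple of $M((f-1)W^3)^{j-1}$.

Let $m=\sum_a m_a$ and $U=m/(f-1)$. Then $m_j\le U/W$ for $j\le k$, so $m_{k+1}\ge m/2$. In particular, the instance has size $(Wf)^{O(k)}$. The sets of types $1,\dots,k$ cover every element through its planted slot. So every \textsc{yes} instance has
\begin{equation}\label{eq:yes}
\opt\le kU/W\le U/(100\alpha).
\end{equation}

\paragraph{The \textsc{no} blueprint.}
The sets of type $k$ have $n_k=m_{k+1}/(f-1)$ planted slots in total. Exchange each of them with an ordinary slot of level $k-1$ in a decoy, using a different decoy each time. Now every set has at most two slots of level $k$. So every \textsc{no} instance has
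\begin{equation}\label{eq:no}
\opt\ge n_k/2\ge U/4 .
\end{equation}

\begin{lemma}\label{lem:indist}
If an algorithm makes $q\le\frac14(Wf)^{(k-2)/4}$ probes, then its acceptance probabilities on random \textsc{yes} and \textsc{no} instances differ by less than $1/3$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, assuming Lemma~\ref{lem:indist}]
By \eqref{eq:yes} and \eqref{eq:no}, an estimate within a factor $\alpha$ distinguishes the two distributions with advantage at least $1/3$.

Given an LCA with expected ratio $\alpha$, query $8(f-1)$ independent uniformly random sets, and accept if one of them is in the cover. On a \textsc{yes} instance this happens with probability at most $0.08$. On a \textsc{no} instance it happens with probability at least $1-\exp(-2)$.

So the estimator and the LCA each need at least $(Wf)^{(k-2)/4}/(32f)=(Wf)^{\Omega(k)}$ probes. Now apply \eqref{eq:scale}.
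\end{proof}

The rest of this section proves Lemma~\ref{lem:indist}. The instances look locally like random trees, so we begin with trees.

\subsection{Distinguishing advantage per probe}
An \emph{explorer} is a finite decision tree that examines a rooted ordered tree of bounded degree. It may inspect the root or any child of an inspected vertex, and an inspection reveals the number of children. Its \emph{cost} is the number of inspections.

For two laws $P,Q$ of random trees, let $\TV_A(P,Q)$ be the total variation distance between the transcripts of the explorer $A$ under $P$ and under $Q$.

\begin{definition}
The \emph{rate} $\lambda(P,Q)$ is the least $\lambda\ge0$ such that every explorer $A$ satisfies
\[
\TV_A(P,Q)\le\lambda\cdot\E_P[\cost(A)].
\]
\end{definition}
Clearly $\lambda(P,Q)\le1$. By averaging, the inequality also holds for randomized explorers, and $\lambda(P,Q)$ is convex in $Q$.

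\begin{lemma}\label{lem:star}
If $\lambda(R,P)\le\mu$ and $\lambda(R,Q)\le\mu$, then $\lambda(P,Q)\le6\mu$.
\end{lemma}
\begin{proof}
Fix an explorer $A$. For a node $v$ of its decision tree, write $P(v)$, $Q(v)$ and $R(v)$ for the probabilities of reaching $v$. Let $A'$ follow $A$, but halt at the first node with $R(v)>2P(v)$. Let $H$ be the set of these halting nodes.

Every internal node of $A'$ has $R(v)\le2P(v)$, so $\E_R[\cost(A')]\le2\,\E_P[\cost(A)]$. Also $P(H)\le R(H)-P(H)\le\TV_{A'}(R,P)$. Therefore
\begin{align*}
\TV_A(P,Q)&=\sum_{\text{leaves }v\text{ of }A}(P(v)-Q(v))^+\le P(H)+\TV_{A'}(P,Q)\\
&\le2\TV_{A'}(R,P)+\TV_{A'}(R,Q)\le6\mu\,\E_P[\cost(A)].\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:product}
Suppose $A$ explores $d$ independent trees, whose joint law is $P=\bigotimes_iP_i$ or $Q=\bigotimes_iQ_i$. Let $\cost_i(A)$ count its inspections in tree $i$. Then
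\[
\TV_A(P,Q)\le\sum_i\lambda(P_i,Q_i)\,\E_P[\cost_i(A)].
\]
\end{lemma}
\begin{proof}
Reaching a given leaf of $A$ is a product event. At a leaf with $P(v)>0$, the ratio $Q(v)/P(v)$ therefore factors as $\prod_iZ_i$, with one likelihood ratio $Z_i$ for each tree. Hence
\[
\TV_A(P,Q)=\E_P\Bigl(1-\prod_iZ_i\Bigr)^+\le\sum_i\E_P(1-Z_i)^+ .
\]
The $i$th term is the distance between transcripts when only $P_i$ is replaced by $Q_i$. Regard the other trees as the random coins of an explorer of tree $i$. This bounds the term by $\lambda(P_i,Q_i)\,\E_P[\cost_i(A)]$.
\end{proof}

Write $\langle P_1,\dots,P_d\rangle$ for the law of a tree whose root has independent subtrees with laws $P_1,\dots,P_d$, placed in uniformly random order.

\begin{lemma}\label{lem:replace}
Let $P=\langle P_1,\dots,P_d,R,\dots,R\rangle$, with $u\ge1$ copies of $R$. Let $Q=\langle P_1,\dots,P_d,R_1,\dots,R_u\rangle$. Then $\lambda(P,Q)\le\frac1u\sum_{j=1}^u\lambda(R,R_j)$.
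\end{lemma}
\begin{proof}
Give $P_1,\dots,P_d$ the same positions in both trees, and condition on these positions. Apply Lemma~\ref{lem:product} to each ordering of $R_1,\dots,R_u$ in the remaining positions. The expected costs are computed in the first tree, so they do not depend on this ordering. Averaging over orderings gives each remaining position the coefficient $\frac1u\sum_j\lambda(R,R_j)$, and the other positions have coefficient $0$. Finally, average over the positions of $P_1,\dots,P_d$.
\end{proof}

\subsection{The rate drops at every level}
A blueprint \emph{unfolds} into random trees as follows. Every tree vertex is a copy of a blueprint vertex. Each of its slots, except the one leading to its parent, independently picks a uniformly random slot of the same kind on the other side of the blueprint. A new copy of the owner of that slot becomes a child, \emph{entered} through that slot. Children are ordered uniformly at random.

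For the \textsc{yes} blueprint, let $\sE_\kappa$ be the law of the subtree at an element entered through a slot of kind $\kappa$. Let $\sS_\kappa$ be the law of the subtree at a set entered through a uniformly random slot of kind $\kappa$. We write kinds as $(j,\mathrm o)$ and $(j,\mathrm p)$, for ordinary and planted. Define
\[
\eps_i=\max\{\lambda(\sE_\kappa,\sE_{\kappa'}):\ \kappa\text{ and }\kappa'\text{ have level at least }i\}.
\]

\begin{lemma}\label{lem:decay}
For $2\le i\le k-1$ we have $\eps_i\le\frac{288}{Wf}\,\eps_{i-1}$. Consequently $\eps_{k-1}\le(Wf)^{-(k-2)/2}$.
\end{lemma}
\begin{proof}
For $1\le i\le k-1$, define a reference law $\sF_i=\langle\cdots\rangle$. Its list consists of $D_j-D_{j+1}$ copies of $\sE_{(j,\mathrm o)}$ for each $j<i$, and $D_i-1$ copies of $\sE_{(i,\mathrm o)}$.

\emph{Sets.} Consider a set of type at least $i+1$, entered through a slot of level at least $i$. By $(\ast)$, its law arises from $\sF_i$ by replacing at most $D_i/W$ of the $D_i-1$ copies of $\sE_{(i,\mathrm o)}$ with laws $\sE_\kappa$ of level at least $i$. By Lemma~\ref{lem:replace}, the rate from $\sF_i$ to this law is at most $2\eps_i/W$.

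Ordinary slots of level $j$ lie in sets of type at least $j+1$, and planted slots of level $j$ lie in sets of type $j$. By convexity,
\begin{equation}\label{eq:sets}
\lambda(\sF_i,\sS_\kappa)\le2\eps_i/W\qquad\text{for every kind $\kappa\ne(i,\mathrm p)$ of level at least $i$.}
\end{equation}
Now let $i\ge2$. Applying \eqref{eq:sets} with $i-1$ gives $\lambda(\sF_{i-1},\sS_{(i,\mathrm p)})\le2\eps_{i-1}/W$. Lemma~\ref{lem:replace} also gives $\lambda(\sF_{i-1},\sF_i)\le\frac{D_i-1}{D_{i-1}-1}\eps_{i-1}\le2\eps_{i-1}/W$. By Lemma~\ref{lem:star},
\begin{equation}\label{eq:planted}
\lambda(\sF_i,\sS_{(i,\mathrm p)})\le12\eps_{i-1}/W .
\end{equation}

\emph{Elements.} Let $\sH_i=\langle\sF_i,\dots,\sF_i\rangle$, with $f-1$ copies. Let $\kappa$ have level at least $i$. The root of $\sE_\kappa$ has $f-1$ subtrees, with laws $\sS_{\kappa'}$ of level at least $i$, and at most one of them has $\kappa'=(i,\mathrm p)$. Lemma~\ref{lem:replace}, \eqref{eq:sets} and \eqref{eq:planted} give
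\[
\lambda(\sH_i,\sE_\kappa)\le\frac{2\eps_i}{W}+\frac{12\eps_{i-1}}{W(f-1)}.
\]
Another application of Lemma~\ref{lem:star} yields
\[
\eps_i\le\frac{12\eps_i}{W}+\frac{72\eps_{i-1}}{W(f-1)}.
\]
Since $W\ge24$ and $f-1\ge f/2$, the first claim follows. The second follows from $\eps_1\le1$ and $Wf\ge288^2$.
\end{proof}

\subsection{From trees to instances}
The \emph{forest} of a blueprint consists of $2q$ independent unfoldings. Half are rooted at uniformly random sets, and half at uniformly random elements.

\begin{lemma}\label{lem:forest}
An explorer that makes at most $s$ inspections distinguishes the \textsc{yes} forest from the \textsc{no} forest with advantage at most $s^2\eps_{k-1}$.
\end{lemma}
\begin{proof}
In hybrid $d$, draw the vertices at depth less than $d$ from the \textsc{no} blueprint, and the others from the \textsc{yes} blueprint. Hybrid $0$ is the \textsc{yes} forest. The explorer inspects only depths less than $s$, so hybrid $s$ gives the same transcript law as the \textsc{no} forest.

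We couple hybrids $d$ and $d+1$ so that they agree at depths less than $d$. Call the sets of types $k$ and $k+1$ \emph{top sets}. The blueprints differ only by exchanges of slots between top sets. So each vertex at depth $d$ can be coupled to be either the same in both hybrids or a top set in both.

In either blueprint, a top set has $D_j-D_{j+1}$ ordinary slots of each level $j\le k-2$, and its other $D_{k-1}$ slots have level at least $k-1$. The entering slot, if there is one, has the same kind in both hybrids. We can therefore couple the orders of the children so that corresponding kinds are equal or both have level at least $k-1$.

Condition on these choices. The subtrees at depth $d+1$ are independent \textsc{yes} unfoldings, and corresponding subtrees have rate at most $\eps_{k-1}$. By Lemma~\ref{lem:product}, the two hybrids give transcripts at distance at most $s\eps_{k-1}$. Sum over $d=0,\dots,s-1$.
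\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indist}]
Fix either blueprint, and generate the instance as the algorithm runs. A vertex is \emph{named} once its identifier occurs in a probe or an answer. When a vertex is named, we expose it, the order of its slots, and all its neighbors. At most $2q$ vertices are named, so at most $K=2q(\Delta+f)$ are exposed.

A new identifier in a probe belongs to a uniformly random unnamed vertex on the appropriate side. An unmatched slot receives a uniformly random unmatched partner of its kind. We make each such choice by drawing from \emph{all} vertices on that side, or from \emph{all} possible partners of that kind, and redrawing if necessary. Call it a \emph{collision} if the first draw belongs to an exposed vertex.

In both blueprints, every multiset of kinds that occurs at a set, or at an element, occurs at $M$ or more vertices of the same side. A draw thus hits a given vertex with probability at most $1/M$. A collision occurs with probability at most $K^2/M$.

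Until a collision occurs, the draws are those that generate the forest, and no named vertex has a repeated neighbor. An explorer of the forest can then simulate the algorithm with $2q$ inspections. It starts a new tree for each new identifier in a probe. It gives a uniformly random unused identifier to each new vertex in an answer. It inspects every named vertex, and inserts the parent, if any, at a uniformly random position in the adjacency list.

By Lemmas~\ref{lem:forest} and~\ref{lem:decay}, the advantage of the algorithm is at most
\[
4q^2\eps_{k-1}+\frac{2K^2}{M}\le\frac14+(Wf)^{k/2+4k+4-6k}<\frac13 .
\]
Here we used $\Delta+f\le(Wf)^{2k+2}$ and $k\ge20$.
\end{proof}

\section{Proof of Corollary~\ref{cor:main}}\label{sec:cor}
Take $\alpha=\ln\Delta$, and let $\mathcal C$ be the cover produced by Algorithm~\ref{alg:main}.

For (i), Markov's inequality gives $|\mathcal C|=O(\log\Delta)\cdot\opt$ with probability at least $0.9$. Also $m\le fn\le f\Delta|\mathcal C|$. By Chebyshev's inequality, querying the LCA on $O(\Delta f)$ random sets gives an estimate in $[\,|\mathcal C|/2,\,2|\mathcal C|\,]$ with probability at least $0.9$. Output twice this estimate. The factor $O(\Delta f)$ is absorbed in the probe bound.

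For (ii), the values $c_e$ are computed in $O(1)$ communication rounds on the incidence graph. Each round of Algorithm~\ref{alg:main} then takes two more. Sets send their weights and $\xi_{S,t}$, and elements reply with the outcome of Step~2. The total is $O(N)$ rounds, and $\log B=\Theta(\log\log\Delta)$ gives the stated bound. \qed

\end{document}
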